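\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Impact of a liquid wedge on a wall]{Existence of self-similar flows for the impact of a liquid wedge on a wall at all angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of a self-similar solution of the two-dimensional free-surface Euler equations when a liquid wedge strikes a rigid wall. This problem was posed by Cumberbatch in 1960. The angle of the wedge, its orientation and its velocity towards the wall are all arbitrary. The same proof covers a liquid wedge of any angle running into a corner, which contains Wagner's water-entry problem as a special case. The solutions have positive pressure, convex free surfaces and contact angles in $(0,\pi/4)$, and their jets obey a sharp lower bound on the speed. The proof takes place in the hodograph plane, where the pressure is a torsion function and the free boundary conditions reduce to one equation for the curvature.
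\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a wedge $K\subset\RR^2=\CC$ of ideal liquid which moves with constant velocity $V$ in a rigid container $\cC$. At time $t=0$ its tip reaches the wall $\{\Im z=0\}$. Two configurations are treated together.

\begin{assumption}\label{config}
One of the following holds.

{\rm (F)} (Flat wall) For some $\ga_+,\ga_->0$ with $\al:=\pi-\ga_+-\ga_->0$,
\[
\cC=\{\Im z>0\},\qquad K=\{\ga_+<\arg z<\pi-\ga_-\},\qquad \Im V<0.
\]

{\rm (C)} (Corner) For some $0<\ga_+<\delta<\pi$, with $\al:=\delta-\ga_+$,
\[
\cC=\{0<\arg z<\delta\},\qquad K=\{\ga_+<\arg z<\delta\},\qquad V=-|V|e^{i\delta}\ne0.
\]
\end{assumption}

In both cases $\al$ is the angle of the liquid, and $\ga_\pm$ are the angles of the air gaps. In case (C) the liquid slides along one side of the corner and hits the other.

For $t>0$ the liquid occupies a domain $\Om(t)\subset\cC$. Its velocity $u$ and pressure $\Pi$ satisfy
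\begin{equation}\label{Euler}
\p_tu+u\cdot\na u+\na\Pi=0,\qquad \na\cdot u=0,\qquad \na\times u=0\qquad\hbox{in}\quad\Om(t).
\end{equation}
The velocity is tangent to $\p\cC$. The free surface moves with the liquid, and $\Pi=0$ on it. There is no gravity and no surface tension.

The data contain no length, so one looks for a solution of the form
\begin{equation}\label{ansatz}
\Om(t)=t\Om,\qquad u(t,tz)=U(z),\qquad \Pi(t,tz)=P(z).
\end{equation}
With $\Gamma=\p\Om\cap\cC$, the problem becomes
\begin{equation}\label{SS}
\begin{cases}
(U-z)\cdot\na U+\na P=0,\quad \overline U\ \hbox{holomorphic}&\hbox{in}\quad\Om,\\
P=0,\quad U-z\ \hbox{tangent to}\ \Gamma&\hbox{on}\quad\Gamma,\\
U\ \hbox{tangent to}\ \p\cC&\hbox{on}\quad\p\Om\cap\p\cC,
\end{cases}
\end{equation}
where $U\to V$ and $\Om$ approaches $K+V$ at infinity.

\bigskip

We first recall earlier work. Case (C) with $\al=\pi/2$ is one half of the vertical entry of a solid wedge into a half-plane of water. It was formulated in 1932 by Wagner \cite{Wagner}. He found that arc length is conserved along the free surface, and that the product $dz\,d\overline U$ is purely imaginary there. Garabedian \cite{Gara} studied oblique entry. Mackie \cite{Mackie} discussed the convexity of the surface and the bound $\pi/4$ for the contact angle. Dobrovol'skaya \cite{Dob} reduced the problem to a nonlinear integral equation. Existence for every solid wedge is due to McLeod and Fraenkel, see the accounts in \cite{FM,FK}, and Fraenkel and Keady \cite{FK} proved that the supremum of the contact angles is less than $\pi/4$. In this existence theory the liquid is initially a half-plane and the flow is symmetric.

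The impact of a \emph{liquid} wedge was introduced by Cumberbatch \cite{Cum} as a model for a breaking wave hitting a wall. This is case (F) with $\ga_+=\ga_-$, and he gave an approximate solution. Zhang, Yue and Tanizawa \cite{ZYT} used an approximate solution of the oblique case to continue the computation of a plunging wave past its impact on a vertical wall. Numerical solutions of the fully nonlinear problem were obtained for solid wedges \cite{WuGX,SW} and for the collision of two liquid wedges \cite{SWO}. As far as we know, existence has not been proved for any instance of (F), nor for (C) with $\al\ne\pi/2$.

These data also lie outside the Cauchy theory for water waves with contact points or angled crests \cite{Poy,MW,KW,Wu19}, since the initial velocity is not tangent to the wall at the contact point. Self-similar waves with a crest and without impact were constructed by S. Wu \cite{Wu12}. For self-similar waves driven by surface tension, see \cite{CCGGP}.

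\subsection{Main result of the paper}
We solve \eqref{SS} for all the data in Assumption \ref{config}. The proof rests on two observations.

The first one is a change of variables. Regard the pressure as a function $p$ of the complex velocity $w=\overline U$. Then \eqref{SS} formally turns into
\begin{equation}\label{hodo}
-\Delta p=2\quad\hbox{in}\quad D,\qquad\quad p=0,\quad \ka\,|\na p|=1\quad\hbox{on}\quad\Sigma,
\end{equation}
where $D$ is the hodograph domain, $\Sigma$ is the image of the free surface and $\ka$ is its curvature. The walls give straight sides with a Neumann condition. The position is recovered from
\[
z=\overline w+2\p_wp.
\]
The domain $D$ is bounded. The whole far field becomes one corner of $D$, whose position and tangents are given by the data, and the contact angles do not appear in the equation.

The second observation is that the height $\Im z$ satisfies a maximum principle even when $\ka|\na p|=1$ is replaced by an inequality. This allows us to compare $\Sigma$ with circles centered on the wall, and it bounds the lengths of the jets from above and from below.

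Two difficulties remain. The function $|\na p|$ is unbounded at one end of each arc of $\Sigma$ and vanishes at the other, so we truncate the equation in a way that respects the maximum principle. Moreover, a solution of \eqref{hodo} gives a flow only if $w\mapsto z$ is injective. To prove this we map $D$ conformally to a half-plane and use the behavior at each corner to compute Wagner's product $dz\,dw$ explicitly.

\begin{theorem}\label{informal} (Informal version of Theorem \ref{main})
For all data in Assumption \ref{config}, system \eqref{SS} has a solution with bounded velocity and positive pressure. Each free surface is a smooth convex curve which meets the wall at an angle in $(0,\pi/4)$. The tip of the jet in the gap of angle $\ga_\pm$ moves along the wall, relative to the incoming wedge, faster than $|\Im V|\cot(\ga_\pm/2)$.
\end{theorem}

\begin{remark}
Reflecting case (C) across the ray $\arg z=\delta$ gives the symmetric impact of a liquid wedge of half-angle $\al$ on a flat wall ($\delta=\pi/2$), on a solid wedge ($\delta>\pi/2$) or into a groove ($\delta<\pi/2$). In particular Cumberbatch's original problem has a symmetric solution for every angle. For $\al=\pi/2$ we get a new proof of existence for Wagner's problem. Reflecting case (F) across the wall gives the collision of two liquid wedges which are mirror images of each other.
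\end{remark}

\begin{remark}
(1) In case (F), gravity parallel to the wall is removed by passing to a freely falling frame. So the theorem gives an exact solution of the gravity water-waves problem for a wedge hitting a vertical wall. (2) We do not prove uniqueness. The qualitative statements refer to the solutions constructed here.
\end{remark}

\subsection{Organization of the paper}
Section \ref{prelim} introduces the hodograph domains and describes the torsion function near their corners. Section \ref{apriori} contains the a priori estimates for the truncated equation. Problem \eqref{hodo} is solved in Section \ref{fixed}. The flow is recovered in Section \ref{flow}, where the main theorem is stated in full.

\subsection{Notations}
\ \\
- The index $j$ runs over $\{+,-\}$ in case (F) and over $\{+\}$ in case (C). Statements for $j=-$ follow from those for $j=+$ by reflection in the imaginary axis.\\
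- $k_j=\cot\ga_j$, so that $\cot(\ga_j/2)=k_j+(1+k_j^2)^{1/2}$. Also $a=\al/\pi$.\\
- $\mu=1$ and $b=0$ in case (F), while $\mu=1/2$ and $b=\cot\delta$ in case (C).\\
- $M\ge1$ is an upper bound for $|k_j|$ and $|b|$.\\
- $z=X+iY$ is the similarity variable, $w=x+iy$ is the hodograph variable, and $\tau$ is the variable in the upper half-plane $\HH$.\\
- $A\asymp B$ means that $A/B$ lies between two positive constants.

\section{Preliminaries}\label{prelim}

After a scaling we have $\Im V=-1$. Adding the same real constant to $z$ and to $U$, we may then assume that
\begin{equation}\label{normal}
V=-i.
\end{equation}
In case (C) this moves the vertex of $\cC$ to $z=b$, and the condition on the second wall becomes $U\in b+e^{i\delta}\RR$. The far field corresponds to $w=i$.

\begin{definition}\label{adm}
Let $L_j>0$, with $L_+>b$. Let $g_j$ be continuous and concave on $[0,L_j]$, of class $C^{1,1}$ on compact subsets of $[0,L_j)$, and such that
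\[
g_j(0)=1,\qquad g_j'(0)=k_j,\qquad g_j(L_j)=0.
\]
Put $\Sigma_\pm=\{\pm x+ig_\pm(x):0<x<L_\pm\}$ and $\Sigma=\bigcup_j\Sigma_j$. The \emph{admissible domain} $D$ is the Jordan domain bounded by $\overline\Sigma$ and by the segment $[-L_-,L_+]$ in case {\rm (F)}, or the two segments $[i,b]$ and $[b,L_+]$ in case {\rm (C)}.
\end{definition}

Such a domain is Lipschitz. Its interior angle is $\mu\pi+\al$ at $i$, lies in $(0,\pi/2]$ at $\pm L_\pm$, and in case (C) equals $\pi-\delta$ at $b$.

Let $p\in H^1(D)$ be the weak solution of
\begin{equation}\label{torsion}
-\Delta p=2\quad\hbox{in}\ D,\qquad p=0\quad\hbox{on}\ \Sigma,\qquad \p_np=0\quad\hbox{on the segments},
\end{equation}
where $n=n_x+in_y$ is the outward unit normal. The function $p+\frac12|w-b|^2$ is harmonic and also satisfies the Neumann condition. Hence
\begin{equation}\label{sup}
0<p\le\tfrac12\max_{\overline D}|w-b|^2\qquad\hbox{in}\quad D.
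\end{equation}
By even reflection $p$ is smooth across the open segments. We write $\widehat D$ for the domain obtained by doubling $D$ across the real axis. By boundary regularity and Hopf's lemma \cite{GT}, $p$ is locally $C^{1,1/2}$ up to $\Sigma$, and
\[
s:=|\na p|>0\qquad\hbox{on}\quad\Sigma.
\]

We define
\begin{equation}\label{Zdef}
Z=\overline w+p_x-ip_y,\qquad Y=\Im Z=-y-p_y,\qquad \om_j=\frac{(1+g_j'^2)^{3/2}}{s},
\end{equation}
where $\om_j$ is regarded as a function on $(0,L_j)$. The function $Z$ is holomorphic because $\Delta p=-2$. By the Neumann condition it is real on the real segment, and in case (C) it maps the open segment $(i,b)$ into the line $b+e^{i\delta}\RR$. On $\Sigma_j$ we have $\na p=-sn$ and $n_y=(1+g_j'^2)^{-1/2}$, so that
\begin{equation}\label{onSigma}
\ka s=-\frac{g_j''}{\om_j},\qquad Y=sn_y-g_j=\frac{1+g_j'^2}{\om_j}-g_j.
\end{equation}
Thus \eqref{hodo} amounts to $-g_j''=\om_j$.

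\begin{lemma}\label{grad}
Let $w_0\in\widehat D$ and $B=B_r(w_0)$. If $B\cap\widehat D$ is convex and $p=0$ on $B\cap\p\widehat D$, then, with an absolute constant $C$,
\[
|\na p(w_0)|\le CA,\qquad A:=r+r^{-1}\sup_{B\cap\widehat D}p.
\]
\end{lemma}
\begin{proof}
Let $d$ be the distance from $w_0$ to $\p\widehat D$, attained at $w_1$. If $d\ge r/8$, this is the interior gradient estimate. Otherwise $\widehat D\cap B_{r/2}(w_1)$ lies in a half-disc centered at $w_1$. Comparison in this half-disc gives $p(w)\le CA|w-w_1|$ in $\widehat D\cap B_{r/4}(w_1)$. The interior estimate in $B_d(w_0)$ finishes the proof.
\end{proof}

Let $f:\HH\to D$ be the conformal mapping with $f(1)=L_+$, $f(\infty)=i$, and $f(-1)=-L_-$ in case (F), $f(-1)=b$ in case (C). We use two classical facts about it.

The first is Warschawski's theorem on a corner formed by two Dini-smooth arcs \cite[Theorem 3.9]{Pom}. At the corner $i$ it gives a constant $c_0>0$ such that, as $\tau\to\infty$ in $\overline\HH$,
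\begin{equation}\label{War}
f(\tau)-i\sim ic_0e^{-i\ga_+}\tau^{-\mu-a},\qquad f'(\tau)\sim-(\mu+a)\,ic_0e^{-i\ga_+}\tau^{-1-\mu-a}.
\end{equation}
Here $ie^{-i\ga_+}$ is the direction in which $\Sigma_+$ leaves $i$.

The second is the Schwarz--Christoffel formula for a boundary whose tangent angle has bounded variation \cite[Section 3.5]{Pom}. Let $\pi/2-\beta$ be the interior angle at $L_+$. Let $\theta=\arg f'$ on $(1,\infty)$, which is nondecreasing with $\theta(1+)=\pi/2+\beta$. Then for fixed $0<\rho\le1/2$ and real $\tau$ with $0<|\tau-1|<\rho/2$,
\begin{equation}\label{SC}
\begin{split}
|f'(\tau)|&\asymp|\tau-1|^{-\frac12-\frac\beta\pi}E(\tau),\\
E(\tau)&=\exp\Big(\frac1\pi\int_{(1,1+\rho)}\log\frac1{|\tau-\tau'|}\,d\theta(\tau')\Big)\ge1.
\end{split}
\end{equation}

\begin{lemma}\label{corners} (Behavior near the corners)
Let $D$ be admissible.

(1) $Z$ is bounded near $\pm L_\pm$. If the interior angle there is less than $\pi/2$, then $\na p\to0$ and $Z\to\pm L_\pm$.

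(2) In case {\rm (C)}, $Z\to b$ as $w\to b$.

(3) There is $c_1>0$ such that, as $\tau\to\infty$ in $\overline\HH$,
\begin{equation}\label{Zinf}
Z(f(\tau))\sim c_1e^{i\ga_+}\tau^{a},\qquad p(f(\tau))=O(|\tau|^{-\mu}).
\end{equation}
In particular $Y\to+\infty$ as $w\to i$.
\end{lemma}
\begin{proof}
(1) Near $L_+$ the domain $\widehat D$ is convex, so $\na p$ is bounded by Lemma \ref{grad}. Suppose that the angle is $\vartheta_0<\pi/2$. Take polar coordinates $(r,\vartheta)$ at $L_+$ with $|\vartheta|\le\vartheta_0$ on $\widehat D$ near $L_+$, and choose $q\in(1,2)$ with $q\vartheta_0<\pi/2$. For large $C$ the function $Cr^q\cos q\vartheta-r^2/2$ is an upper barrier. So $p\le Cr^q$, and Lemma \ref{grad} gives $|\na p|\le Cr^{q-1}$.

(2) The function $p+\frac12|w-b|^2$ is harmonic with Neumann data in a sector of angle $\pi-\delta<\pi$. Its gradient, which is $\overline Z-b$, therefore tends to zero at the vertex.

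(3) Put $\zeta=\tau^{-\mu}$. A neighborhood of $i$ in $D$ becomes a lower half-disc in case (F). In case (C) it becomes a quarter-disc, and we reflect $p$ evenly across the Neumann side to get a lower half-disc again. There $p$ is positive, has finite Dirichlet integral and vanishes on the diameter. Moreover $\Delta_\zeta p=-2|dw/d\zeta|^2$ is bounded by \eqref{War}. Hence $p$ is $C^1$ in $\zeta$ up to the diameter, and Hopf's lemma gives $2\p_\zeta p(0)=ic_2$ with $c_2>0$. By \eqref{War},
\[
Z-\overline w=\frac{2\p_\zeta p}{dw/d\zeta}\sim\frac{ic_2}{(1+a/\mu)\,ic_0e^{-i\ga_+}\tau^{-a}},
\]
and \eqref{Zinf} follows. The argument of $e^{i\ga_+}\tau^a$ stays in $[\ga_+,\ga_++\al]\subset(0,\pi)$, so $Y\to+\infty$.
\end{proof}

\begin{lemma}\label{stab} (Dependence on the domain)
Let $D^m$ and $D$ be admissible. Suppose that $L_j^m\to L_j$, and that $g_j^m(L_j^m\,\cdot)\to g_j(L_j\,\cdot)$ uniformly on $[0,1]$, with second derivatives uniformly bounded on compact subsets of $[0,1)$. Then $Z^m\to Z$ locally uniformly in $D$, and $\om_j^m(L_j^m\,\cdot)\to\om_j(L_j\,\cdot)$ locally uniformly on $(0,1)$.
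\end{lemma}
\begin{proof}
Extend $p^m$ by zero to $\HH$ in case (F), and to $\HH$ slit along $[b,i]$ in case (C). These functions are bounded in $L^\infty$ and in $H^1$, by \eqref{sup} and $\int|\na p^m|^2=2\int p^m$. Any weak limit vanishes outside $\overline D$, so it has zero trace on $\Sigma$. Test functions for \eqref{torsion} that vanish near $\overline\Sigma$ are dense, and each of them is a test function for $D^m$ when $m$ is large. So the limit is $p$. Interior estimates and uniform $C^{1,1/2}$ estimates near compact parts of the arcs give convergence of the gradients. Since $s>0$ on $\Sigma$, the claim follows.
\end{proof}

\section{A priori estimates for a truncated problem}\label{apriori}

For $N\ge1$ let $T_N(r)=\min\{N,\max\{1/N,r\}\}$. In this section $D$ is an admissible domain with $g_j\in C^{1,1}([0,L_j])$ and
\begin{equation}\label{trunc}
-g_j''=\lambda_jT_N(\om_j)\qquad\hbox{on}\quad(0,L_j)
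\end{equation}
for some constants $\lambda_j\ge0$. The right side is locally H\"older continuous, so $p$ is $C^2$ up to $\Sigma$ by the Schauder estimates. The angles at $\pm L_\pm$ are less than $\pi/2$. By Lemma \ref{corners}, $Y$ is a nonconstant harmonic function which is continuous on $\overline D\setminus\{i\}$ and vanishes on the closed real segment.

\subsection{A maximum principle for the height}

\begin{lemma}\label{Hopf}
If $Y$ has a local minimum, relative to $\overline D$, at a point of $\Sigma$, then $\ka s>1$ there. If it has a local maximum, then $\ka s<1$. In case {\rm (C)} it has no local extremum on the open segment $(i,b)$.
\end{lemma}
\begin{proof}
Let $e=(e_x,e_y)$ be a unit tangent to $\Sigma$. The matrix $H=I+\na^2p$ is symmetric and trace-free, and $\na Y=-H(0,1)^T$. Differentiating $p=0$ twice along $\Sigma$ gives $\na^2p\,e\cdot e=-\ka s$. So, with $h=He\cdot n$,
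\[
-\p_eY=(1-\ka s)e_y+hn_y,\qquad -\p_nY=he_y-(1-\ka s)n_y.
\]
At an extremum $\p_eY=0$. Eliminating $h$ and using $e_y^2+n_y^2=1$, we find
\[
\p_nY=\frac{1-\ka s}{n_y},\qquad n_y>0.
\]
By Hopf's lemma $\p_nY$ is negative at a minimum and positive at a maximum.

On $(i,b)$ the function $Z$ takes its values in a line that is not horizontal. If the tangential derivative of $Y$ vanishes at a point, then $Z'=0$ there. Hopf's lemma excludes this at an extremum.
\end{proof}

\subsection{Bounds for the lengths of the jets}

\begin{proposition}\label{lower} (Lower bound)
Suppose that $\lambda_j\le1$ and $\max g_j\le N$ for every $j$. Then $Y\ge0$ in $D$, and
\begin{equation}\label{convex}
0\le-g_j''\le\frac{1+g_j'^2}{g_j}.
\end{equation}
Consequently $g_j^2+x^2$ is convex and $L_j\ge\cot(\ga_j/2)$.
\end{proposition}
\begin{proof}
Suppose that $Y$ is negative somewhere. Since $Y\to+\infty$ at $i$, it attains a negative minimum, and by Lemma \ref{Hopf} it does so on some $\Sigma_j$. At this point \eqref{onSigma} gives $\om_j>1/g_j\ge1/N$. Hence $T_N(\om_j)\le\om_j$ and $\ka s\le\lambda_j\le1$, which contradicts Lemma \ref{Hopf}.

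So $Y\ge0$, and \eqref{onSigma} gives $\om_j\le(1+g_j'^2)/g_j$. The number $1/N$ satisfies the same bound, and \eqref{convex} follows. It says that $(g_j^2+x^2)''\ge0$. Comparing with the tangent line at $x=0$, we get
\begin{equation}\label{tangent}
g_j(x)^2+x^2\ge1+2k_jx.
\end{equation}
At $x=L_j$ this is the bound for $L_j$.
\end{proof}

\begin{proposition}\label{upper} (Upper bound)
There is $L_*$, depending only on $M$, with the following property. If $L_j$ is the largest of the lengths and $L_j\ge L_*$, then $\lambda_j<1$.
\end{proposition}
\begin{proof}
We may take $j=+$, and we drop this index. Suppose that $\lambda\ge1$. Below, $C$ depends only on $M$, and $o(\cdot)$ refers to $L\to\infty$, uniformly in $D$ and $N$. Since $g_j\le1+Mx$, the domain lies in a disc of radius $CL$. By \eqref{sup},
\begin{equation}\label{energy}
p\le CL^2,\qquad\int_D|\na p|^2=2\int_Dp\le CL^4.
\end{equation}

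{\bf Step 1.} Smallness of $p$ near the origin. Let $x_0=M+1$. Choose $R>M$, depending only on $M$, such that $B_R(b)$ contains $i$ and $\overline D\cap\{x=x_0\}$. For $r>R$ the upper half of $\p B_r(b)$ is not contained in $\overline D$: the point $ir$ is outside in case (F), and the point $b-r$ is outside in case (C). So every component of $D\cap\p B_r(b)$ has an endpoint on $\overline\Sigma$, where $p=0$. Therefore
\[
\sup_{D\cap\p B_r(b)}p^2\le\pi r\int_{D\cap\p B_r(b)}|\na p|^2.
\]
By \eqref{energy}, the right side is at most $CL^4/\log L$ for some $r\in(R,\sqrt L)$. The maximum principle for $p+\frac12|w-b|^2$ in $D\cap B_r(b)$ now gives
\begin{equation}\label{neck}
p\le CL^2(\log L)^{-1/2}+L=o(L^2)\qquad\hbox{on}\quad D\cap\{x=x_0\}.
\end{equation}

{\bf Step 2.} A gradient bound. The set $\widehat D\cap\{x>x_0\}$ is convex and lies in the sector $\{|y|<M(x+1)\}$. Let $(r,\vartheta)$ be polar coordinates at $-1$, and fix $q\in(1,2)$ with $q\arctan M<\pi/2$. For large $C$ the function $CL^{2-q}r^q\cos q\vartheta-r^2/2$ is nonnegative on this set, and its Laplacian is $-2$. Together with \eqref{neck} this gives
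\[
p\le CL^{2-q}|w+1|^q+o(L^2)\qquad\hbox{in}\quad\widehat D\cap\{x>x_0\}.
\]
Let $\eta\in(0,1)$ be fixed. We apply Lemma \ref{grad} with radius $\eta L/2$. For large $L$ we get
\[
|\na p|\le C\eta^{q-1}L+o(L)\quad\hbox{on}\ x=\eta L,\qquad|\na p|\le C\eta^{-1}L\quad\hbox{for}\ x\ge\eta L.
\]
Let $\eps\in(0,1)$, to be chosen at the end, and put $m=\eps L$. We fix $\eta\le\eps$ so small that $|\na p|\le m$ on $x=\eta L$ for all large $L$.

{\bf Step 3.} We claim that $Y\le m$ in $D\cap\{x>\eta L\}$. This holds on the real segment and on $x=\eta L$. If the claim fails, $Y$ has a maximum larger than $m$ at a point of $\Sigma_+$ with $x>\eta L$. There $sn_y>m$ by \eqref{onSigma}, so for large $L$
\[
\om=\frac{s^2}{(sn_y)^3}\le\frac{C\eta^{-2}L^2}{\eps^3L^3}\le1.
\]
Hence $T_N(\om)\ge\om$ and $\ka s\ge\lambda\ge1$, which contradicts Lemma \ref{Hopf}.

{\bf Step 4.} Comparison with a circle. By Step 3 and \eqref{onSigma},
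\[
\om\ge\frac{1+g'^2}{g+m}\qquad\hbox{on}\quad(\eta L,L).
\]
Let $x_1$ be the largest point of $[\eta L,L]$ at which $g'\ge-1$, and let $x_1=\eta L$ if there is none. On $(\eta L,x_1)$ we have $|g'|\le M$, so the right side above is at most $1$ for large $L$. Then \eqref{trunc} gives $-g''\ge(1+g'^2)/(g+m)$ on this interval. In other words, $(g+m)^2+(x-\eta L)^2$ is concave there. With $d=x_1-\eta L$ and $G=g(\eta L)+m\le C\eps L$, we obtain
\[
(g(x_1)+m)^2+d^2\le G^2+2MGd.
\]
So $d+g(x_1)\le CG$. Beyond $x_1$ we have $g'\le-1$, and hence $L-x_1\le g(x_1)$. Altogether
\[
L\le\eta L+d+g(x_1)\le C\eps L.
\]
This is a contradiction once $\eps$ is small in terms of $M$.
\end{proof}

\section{Solution of the hodograph problem}\label{fixed}

\begin{proposition}\label{exist}
There is an admissible domain $D$ such that $\Sigma$ is smooth and
\begin{equation}\label{eq}
\ka s=1\qquad\hbox{on}\quad\Sigma.
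\end{equation}
It satisfies $Y\ge0$, \eqref{convex} and \eqref{tangent}. Moreover $\cot(\ga_j/2)<L_j\le L_*$, where $L_*$ depends only on $M$.
\end{proposition}
\begin{proof}
{\bf Step 1.} A map on a compact convex set. Take $L_*>3M$ from Proposition \ref{upper}, and let $N\ge1+ML_*$. Choose $\ell_j$ with
\[
\max\{0,k_j\}<\ell_j<\cot(\ga_j/2).
\]
Then $\ell_+>b$. Put $L_j^*=L_*$ if $k_j\ge0$, and $L_j^*=\min\{L_*,1/|k_j|\}$ if $k_j<0$. In both cases $L_j^*>\cot(\ga_j/2)$. Let
\[
\mathcal X=\prod_j\Big([\ell_j,L_j^*]\times\{h\in L^2(0,1):1/N\le h\le N\}\Big).
\]
With the weak topology of $L^2$, this set is convex, compact and metrizable.

Given $(L_j,h_j)_j\in\mathcal X$, define
\[
\lambda_j=\frac{1+k_jL_j}{\int_0^{L_j}(L_j-\xi)h_j(\xi/L_j)\,d\xi}\ge0,
\]
\[
g_j(x)=1+k_jx-\lambda_j\int_0^x(x-\xi)h_j(\xi/L_j)\,d\xi.
\]
These functions are concave, belong to $C^{1,1}([0,L_j])$ and vanish at $L_j$. So they define an admissible domain. We map $(L_j,h_j)_j$ to $(\widetilde L_j,\widetilde h_j)_j$, where
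\[
\widetilde h_j=T_N\big(\om_j(L_j\,\cdot)\big)
\]
and $\widetilde L_j$ is the point of $[\ell_j,L_j^*]$ nearest to $L_j+\lambda_j-1$.

Along a convergent sequence in $\mathcal X$ the numbers $\lambda_j$ converge, and the functions $g_j(L_j\,\cdot)$ converge in $C^1$ with bounded second derivatives. By Lemma \ref{stab} and dominated convergence the map is continuous. The Schauder--Tychonoff theorem gives a fixed point, and its domain satisfies \eqref{trunc}.

{\bf Step 2.} At the fixed point $\lambda_j=1$. Suppose that $\lambda_j>1$ for some $j$. Then $\widetilde L_j=L_j$ forces $L_j=L_j^*$. Since $\lambda_j\ne0$, we have $1+k_jL_j\ne0$, and so $L_j=L_*$. Thus $L_j$ is the largest length, and we contradict Proposition \ref{upper}.

Hence $\lambda_j\le1$ for every $j$. Proposition \ref{lower} applies and gives $L_j>\ell_j$. Now $\widetilde L_j=L_j$ excludes $\lambda_j<1$.

{\bf Step 3.} The limit $N\to\infty$. The concave function $g_j$ lies above its chord, and the convex function $g_j^2+x^2$ lies below its chord. Therefore
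\begin{equation}\label{chord}
(1-x/L_j)^2\le g_j(x)^2\le(L_j-x)(x+1/L_j).
\end{equation}
By concavity and \eqref{convex}, the functions $g_j(L_j\,\cdot)$ are bounded in $C^{1,1}$ on compact subsets of $[0,1)$, uniformly in $N$. Along a subsequence the lengths converge, and these functions converge in $C^1_{\rm loc}([0,1))$. By \eqref{chord} they also converge uniformly on $[0,1]$. The limit is admissible and satisfies \eqref{convex} and \eqref{tangent}.

By Lemma \ref{stab}, we have $Y\ge0$ in the limit, and $\om_j$ converges locally uniformly to a positive continuous function. So on each compact subinterval the truncation is inactive for large $N$, and the limit solves $-g_j''=\om_j$. This is \eqref{eq}. The Schauder estimates then show inductively that $g_j$ is smooth on $(0,L_j)$.

Finally, \eqref{onSigma} gives $(g_j^2+x^2)''=2\om_jY$. This is nonnegative, and it is positive near $x=0$ by Lemma \ref{corners}. Hence \eqref{tangent} is strict at $x=L_j$, that is, $L_j>\cot(\ga_j/2)$.
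\end{proof}

\section{Construction of the flow}\label{flow}

Let $\nu=\pi/\al$ in case (F) and $\nu=\pi/(2\al)$ in case (C), so that $\nu=\mu/a$. Let $d_+=e^{i\ga_+}$ and $d_-=-e^{-i\ga_-}$ be the directions of the free edges of $K$. We can now state the main theorem in full, without the normalization \eqref{normal}.

\begin{theorem}\label{main}
Under Assumption \ref{config} there is a solution $(\Om,U,P)$ of \eqref{SS} with the following properties.

(1) $\Om\subset\cC$ is simply connected. Its free surface consists of disjoint smooth curves $\Gamma_j$, each running from a contact point $z_j\in\RR$ to infinity. The functions $U$ and $P$ are bounded and continuous on $\overline\Om$. They are smooth up to the boundary except at the contact points and, in case {\rm (C)}, at the vertex.

(2) $P>0$ in $\Om$, and its outward normal derivative is negative on $\Gamma_j$. The curvature of $\Gamma_j$ does not vanish, and the air region between $\Gamma_j$ and the dry wall is convex. The contact angles lie in $(0,\pi/4)$.

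(3) Let $Z_j(s)$ be the point of $\Gamma_j$ at arc length $s$ from $z_j$. At infinity,
\[
U-V=O(|z|^{-1-\nu}),\qquad P=O(|z|^{-\nu}),\qquad Z_j(s)=V+sd_j+O(s^{-1-\nu}).
\]
In particular the solution \eqref{ansatz} of \eqref{Euler} attains the initial data:
\[
\big|\Om(t)\,\triangle\,(K+tV)\big|+\int_{\Om(t)}|u-V|^2\le Ct^2.
\]

(4) The contact points satisfy $\pm(z_\pm-\Re V)>|\Im V|\cot(\ga_\pm/2)$. In case {\rm (F)} the maximum of the pressure on the wall is at least $|\Im V|^2/(2\sin^2\ga_j)$ for both $j$.
\end{theorem}

\begin{proof}
We assume \eqref{normal}. Let $D$ be given by Proposition \ref{exist}, and put $F=Z\circ f$. By Kellogg's theorem $f$ and $F$ are smooth on $\overline\HH\setminus\{\pm1\}$, and $f'\ne0$ there.

\medskip
{\bf Step 1.} Wagner's product. We show that, for some $c>0$,
\begin{equation}\label{Wag}
F'(\tau)f'(\tau)=c\,(1-\tau)^{-\frac32}(1+\tau)^{-\mu-\frac12},
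\end{equation}
where the powers are positive on $(-1,1)$.

Let $\sigma$ be counterclockwise arc length on $\Sigma$, so that $dw/d\sigma=in$ and $dn/d\sigma=i\ka n$. On $\Sigma$ we have $\overline Z=w-sn$. Differentiating and using \eqref{eq}, we obtain
\begin{equation}\label{dZ}
Z-\overline w=-s\,\overline n,\qquad\frac{dZ}{d\sigma}=-\frac{ds}{d\sigma}\,\overline n.
\end{equation}
So $dZ\,dw$ is purely imaginary on $\Sigma$. It is real on the real segment. It is also real on $(i,b)$ in case (C), where $dZ$ is parallel to $e^{i\delta}$ and $dw$ to $e^{-i\delta}$. Hence
\[
Q(\tau)=F'(\tau)f'(\tau)(1-\tau)^{\frac32}(1+\tau)^{\mu+\frac12}
\]
is real on $\RR\setminus\{\pm1\}$. By reflection it is holomorphic in $\CC\setminus\{\pm1\}$.

Near $\tau_0=\pm1$ the function $F$ is bounded by Lemma \ref{corners}, and $f$ is continuous. Cauchy's estimates give $F'f'=o(|\Im\tau|^{-2})$. At infinity we use \eqref{War}, \eqref{Zinf} and Cauchy's estimate for $F'$. Thus
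\[
Q=o\Big(\frac{|\tau-\tau_0|}{|\Im\tau|^2}\Big)\quad\hbox{as}\ \tau\to\tau_0,\qquad Q=O\Big(\frac{|\tau|}{|\Im\tau|}\Big)\quad\hbox{as}\ \tau\to\infty.
\]
The function $|Q|^{1/4}$ is subharmonic, and $|\Im\tau|^{-1/2}$ is locally integrable. Averaging over discs centered at $\tau$, of radius $|\tau-\tau_0|/2$ and $|\tau|/2$ respectively, we get $Q=o(|\tau-\tau_0|^{-1})$ near $\tau_0$ and $Q=O(1)$ at infinity. So $Q$ is a constant $c$. Since $\Im F$ is nonnegative, nonconstant and zero on $(-1,1)$, Hopf's lemma gives $F'>0$ on that interval. Hence $c>0$.

In particular $F'\ne0$ on $\overline\HH\setminus\{\pm1\}$. By \eqref{dZ}, $s$ is strictly monotone on each arc, and it tends to infinity at $i$ by \eqref{Zinf}. Regarding $s$ as a function of $\tau>1$, we have
\begin{equation}\label{ODE}
s'=|F'|,\qquad\theta'=\ka|f'|=\frac{|f'|}{s},\qquad\arg F'=\frac{3\pi}2-\theta.
\end{equation}

\medskip
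{\bf Step 2.} The contact angle. We show that the number $\beta\ge0$ in \eqref{SC} lies in $(0,\pi/4)$.

Suppose that $\beta=0$. Choose $\rho$ in \eqref{SC} so small that $\eps:=(\theta(1+\rho)-\theta(1+))/\pi<1/8$. By Jensen's inequality $E(\tau)$ is at most an average over $\tau'$ of the functions $|\tau-\tau'|^{-\eps}$. So for small $r$ and $I_r=(1+r,1+2r)$,
\[
\int_{I_r}|f'|\le Cr^{\frac12-\eps}.
\]
By \eqref{Wag} and the Cauchy--Schwarz inequality,
\[
r^{\frac12}\le C\Big(\int_{I_r}|F'f'|^{\frac12}\Big)^2\le C\int_{I_r}|F'|\int_{I_r}|f'|\le C\,s(1+2r)\,r^{\frac12-\eps}.
\]
Thus $s(1+r)\ge r^\eps/C$ for all small $r$, and \eqref{ODE} gives $\int_{I_r}d\theta\le Cr^{1/2-2\eps}$. Summing over dyadic $r$, we see that $\log(\tau'-1)$ is integrable for $d\theta$ near $1$. So $E$ is bounded for $\tau<1$. Then \eqref{SC} and \eqref{Wag} give $F'(\tau)\ge C^{-1}(1-\tau)^{-1}$ as $\tau\uparrow1$. This is impossible because $F$ is bounded near $1$.

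Hence $\beta>0$. By Lemma \ref{corners}, $F$ is continuous at $1$, with $F(1)=L_+$ and $s(1+)=0$. Since $E\ge1$, formulas \eqref{SC}, \eqref{Wag} and \eqref{ODE} give in turn, as $\tau\downarrow1$,
\[
|F'|\le C(\tau-1)^{\frac\beta\pi-1},\qquad s\le C(\tau-1)^{\frac\beta\pi},\qquad\theta'\ge C^{-1}(\tau-1)^{-\frac12-\frac{2\beta}\pi}.
\]
As $\theta$ is bounded, we must have $\beta<\pi/4$.

\medskip
{\bf Step 3.} The liquid domain. Let $\Gamma_+=Z(\Sigma_+)$. By \eqref{ODE} and Step 2, $s$ is the arc length on $\Gamma_+$ measured from $z_+=L_+$. The angle $\theta$ increases strictly from $\pi/2+\beta$ to $3\pi/2-\ga_+$. So the tangent angle $\varphi=\arg F'$ of $\Gamma_+$ decreases from $\pi-\beta$ to $\ga_+$, with nonzero derivative. It follows that $\Gamma_+$ is the graph $X=X_+(Y)$, $Y>0$, of a convex function, and that the angle between $\Gamma_+$ and the wetted wall is $\beta$.

In the same way, $F$ maps $(-\infty,-1)$ bijectively onto a graph $X=X_-(Y)$, $Y>0$. In case (F) this is the curve $\Gamma_-$. In case (C) it is the ray $b+e^{i\delta}\RR_+$, because $F'\ne0$, $F(-1)=b$ and $Y\to+\infty$. Finally, $F$ maps $[-1,1]$ increasingly onto $[X_-(0),X_+(0)]$. We put
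\[
\Om=\{X+iY:\ Y>0,\ X_-(Y)<X<X_+(Y)\}.
\]

We apply the argument principle on large half-discs in $\HH$. By \eqref{Zinf}, $\Im F$ tends to $+\infty$ uniformly on their semicircles. So for a point $X+iY\notin F(\RR)$ the number of preimages is $1$ if it lies in $\Om$, is $-1$ if $Y>0$ and $X_+(Y)<X<X_-(Y)$, and is $0$ otherwise. The second case cannot occur, so $X_-\le X_+$.

Suppose that $X_-(Y_0)=X_+(Y_0)$ for some $Y_0>0$. Since $F'\ne0$ on $(1,\infty)$, the image $F(\HH)$ contains the points at height $Y_0$ immediately to the left of $\Gamma_+$. But these points have no preimage by the count above. Hence $X_-<X_+$ everywhere, and the two graphs do not meet. As $F(\HH)$ is open, we conclude that $Z$ is a conformal mapping of $D$ onto $\Om$, and a homeomorphism of $\overline D\setminus\{i\}$ onto $\overline\Om$.

\medskip
{\bf Step 4.} The equations. Let
\[
W=Z^{-1},\qquad U=\overline W,\qquad P=p\circ W.
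\]
These functions have the regularity stated in (1). By \eqref{Zdef},
\[
2\p_zP=(2\p_wp)\,W'=(z-U)W'.
\]
Since $W$ is holomorphic, the right side equals $-(U-z)\cdot\na W$. Taking complex conjugates gives the first equation of \eqref{SS}.

On $\Gamma_j$ we have $P=0$, and \eqref{dZ} reads
\begin{equation}\label{kin}
Z_j(s)-U=s\,Z_j'(s).
\end{equation}
So $U-z$ is tangent to $\Gamma_j$. On the real wall $U$ is real. On the second wall of case (C) we have $W\in(i,b)$, so $U\in b+e^{i\delta}\RR$. This proves \eqref{SS}. Moreover $P>0$ in $\Om$ and $|\na P|=s|W'|>0$ on $\Gamma_j$. With Steps 2 and 3, this proves (1) and (2).

\medskip
{\bf Step 5.} The far field and the bounds. By \eqref{Zinf} we have $|z|\asymp|\tau|^a$ at infinity. The estimates for $U$ and $P$ then follow from \eqref{War} and \eqref{Zinf}. On $\Gamma_+$ we have $s\asymp\tau^a$, so \eqref{ODE} gives $\theta'=O(\tau^{-1-\mu-2a})$. Hence $\varphi-\ga_+=O(s^{-2-\nu})$. Inserting this in \eqref{kin}, we get
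\[
Z_+(s)=U+se^{i\varphi}=V+sd_++O(s^{-1-\nu}).
\]
Thus $\Om\triangle(K+V)$ has finite area, in the original coordinates, and $U-V\in L^2(\Om)$. Scaling gives the last estimate in (3).

The first claim in (4) is the bound $L_j>\cot(\ga_j/2)$. In case (F) we have $k_++k_->0$, so \eqref{tangent} shows that $\widehat D$ contains the disc $\{x^2+y^2<1+2k_+x\}$. Its center is $k_+$ and its radius is $1/\sin\ga_+$. Comparison with the torsion function of this disc gives $p(k_+)\ge1/(2\sin^2\ga_+)$, and $Z(k_+)$ is a point of the wall. The same holds for $j=-$.
\end{proof}

We end by showing that the bound for the speed of the jets is attained in the limit of thin wedges.

\begin{proposition}\label{thin}
In case {\rm (F)}, let $(\ga_+,\ga_-)\to(\ga,\pi-\ga)$ with $0<\ga<\pi$. Then the solutions constructed above satisfy $L_+\to\cot(\ga/2)$ and $L_-\to\tan(\ga/2)$.
\end{proposition}
\begin{proof}
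The constant $M$, and hence $L_*$, can be chosen uniformly. The proof of Lemma \ref{stab} allows the slopes $k_j$ to vary. So, as in Step 3 of the proof of Proposition \ref{exist}, every sequence has a subsequence whose domains converge to a solution of \eqref{eq} with $\al=0$.

The boundary of the limit domain is $C^{1,1}$ near $i$. So $Z$ is bounded there, and \eqref{War} holds with $a=0$. The proof of \eqref{Wag} applies and gives a real constant $c$. If $c\ne0$, then $\tau F'(\tau)$ has a nonzero limit at infinity, and $F$ is unbounded. Hence $c=0$ and $Z$ is a real constant. By \eqref{Zdef}, $p+\frac12|w-Z|^2$ is constant, so $D$ is a half-disc centered on the real axis. Its boundary passes through $i$ with slope $\cot\ga$. Its center is therefore $\cot\ga$ and its radius is $1/\sin\ga$, which gives the two limits.
\end{proof}

\end{document}
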